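\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Noether's Problem and Generic Galois Extensions\\ in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{\textit{2020 Mathematics Subject Classification}. 12F12, 13A50, 14E08, 14G22.}
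\footnotetext{\textit{Keywords and phrases}. Noether's problem, generic Galois extensions, retract rationality, reduction modulo $p$, Frobenius groups.}
\endgroup

\begin{abstract}
\noindent Let $G$ be a finite group and let $k(G)$ be the field of invariants of its regular representation over a field $k$. We prove that a positive answer to Noether's problem in characteristic zero produces generic Galois extensions in every characteristic. If $\Q(G)$ is stably rational, then $k(G)$ is retract $k$-rational for every infinite field $k$. If $\C(G)$ is stably rational, the same holds for every algebraically closed field $k$. No prime is excluded, not even the divisors of $|G|$. More precisely, stable rationality of $K(G)$ passes from a discretely valued field $K$ of mixed characteristic to its residue field, up to a purely inseparable extension. As an application, every non-solvable Frobenius group has a generic Galois extension over every infinite field of positive characteristic.
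\end{abstract}

%----------------------------------------------------------------
\section{Introduction}

Over any field $k$, a finite group $G$ permutes the variables of $k(x_g:g\in G)$ through its regular representation. Write $k(G)$ for the field of invariants. Noether's problem is to decide when $k(G)$ is purely transcendental over $k$. A positive answer parametrizes all Galois extensions with group $G$ of infinite fields containing $k$, and Saltman identified the weaker property which is equivalent to such a parametrization.

\begin{defn}\label{d:rat}
A finitely generated extension $L$ of $k$ is \emph{$k$-rational} if it is purely transcendental, and \emph{stably $k$-rational} if it becomes so after finitely many variables are adjoined. For infinite $k$, it is \emph{retract $k$-rational} if it is the fraction field of a $k$-algebra which is a retract of a localized polynomial ring $k[b_1,\dots,b_s][1/f]$.

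A \emph{generic $G$-Galois extension} over $k$ is a $G$-Galois algebra over a ring $k[b_1,\dots,b_s][1/f]$ which specializes to every $G$-Galois algebra over every field containing $k$. For infinite $k$, one exists exactly when $k(G)$ is retract $k$-rational \cite{Sa1,Sa2}, \cite[Theorem 1.2]{Ka2}.
\end{defn}

Positive results on these questions usually carry a restriction on the characteristic. For instance, Kang \cite[Theorem 1.8]{Ka1} showed that $k(G)$ is retract rational for a non-solvable Frobenius group $G$, provided that $\operatorname{char}k=2$, or that $\operatorname{char}k=0$ and $k(\zeta_8)/k$ is cyclic. The restriction enters through two solutions of Noether's problem \cite{Pl,KZ} which were obtained in characteristic zero. Sometimes a construction can be carried out over $\mathbb Z$, as in the recent solution for the alternating groups by Scavia, Tschinkel and Zhang \cite{STZ}. In general, a transcendence basis generating $\Q(G)$ can be reduced modulo $p$ only for $p$ outside a finite set which depends on the basis.

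We show that, for the existence of generic Galois extensions, there are no exceptional primes.

\begin{theorem}\label{t:global}
Let $G$ be any finite group.

{\rm (1)} If $\Q(G)$ is stably $\Q$-rational, then $k(G)$ is retract $k$-rational for every infinite field $k$.

{\rm (2)} If $\C(G)$ is stably $\C$-rational, then $k(G)$ is retract $k$-rational for every algebraically closed field $k$.

{\rm (3)} If $K$ is a number field and $K(G)$ is stably $K$-rational, then $k(G)$ is retract $k$-rational for every infinite field $k$ which admits a ring homomorphism $\mathcal O_K\to k$.
\end{theorem}

This follows from a local statement with a stronger conclusion.

\begin{theorem}\label{t:local}
Let $R$ be a discrete valuation ring with fraction field $K$ of characteristic $0$ and residue field $k$ of characteristic $p>0$. Let $G$ be any finite group. If $K(G)$ is stably $K$-rational, then there are variables $a_1,\dots,a_r$ such that $k(G)(a_1,\dots,a_r)$ is a finite purely inseparable extension of a $k$-rational field. Moreover $k'(G)$ is retract $k'$-rational for every infinite field $k'\supset k$.
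\end{theorem}

Thus a solution of Noether's problem over $\Q$ settles the inverse Galois problem for the same group in all characteristics.

\begin{theorem}\label{t:igp}
Suppose that $\Q(G)$ is stably $\Q$-rational. Then $G$ is a Galois group over every Hilbertian field. Over every global field there is a Galois field extension with group $G$ whose completions at finitely many given places are arbitrarily prescribed $G$-Galois algebras.
\end{theorem}

We also obtain the characteristics missing from Kang's theorem.

\begin{theorem}\label{t:frob}
If $G$ is a non-solvable Frobenius group, then $k(G)$ is retract $k$-rational for every infinite field $k$ of positive characteristic.
\end{theorem}

The closest earlier results are the specialization theorems of Nicaise and Shinder \cite{NS} and of Kontsevich and Tschinkel \cite{KT}. They attach to a function field over a discretely valued field a \emph{volume}, which is an integral combination of (stable) birational types over the residue field. Two things prevent a direct application here. Their constructions use resolution of singularities and weak factorization, so they need residue characteristic zero. Also, the volume is computed from a model with mild singularities, whereas a linear quotient has wild quotient singularities at a prime dividing $|G|$. See Ambrosi and Valloni \cite{AV} for obstructions to smooth models in this situation.

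We use a version of the volume which forgets purely inseparable extensions. It is an integral with respect to the Euler characteristic on a space of valuations, taken one variable at a time. The plan of integrating in this way and then exchanging two variables comes from Hrushovski and Kazhdan \cite{HK}. The use of successive fibrations in curves follows de Jong \cite{dJ} and Hrushovski and Loeser \cite{HL}. The main point is Theorem \ref{t:volG}: the volume of $K(G)$ is the class of $k(G)$, whatever $p$ is. We prove it without resolving any singularity, by integrating over two copies of the regular representation in both orders. The inseparable ambiguity then does no harm, because Galois extensions descend along purely inseparable extensions.

Section 2 collects the structure theory of curves that we need, and Section 3 introduces the functions to be integrated. The theorems above are proved at the end of Section 4. Section 5 discusses their limits.

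\medskip
\noindent\textbf{Standing notations.}
From here through Theorem \ref{t:volG}, $R$, $K$ and $k$ are as in Theorem \ref{t:local}. A \emph{function field} is a finitely generated extension $F$ of $K$. A \emph{model} of $F$ is an integral projective $R$-scheme with function field $F$. Valuations are real absolute values extending a fixed one on $K$, and $\kappa(v)$ is the residue field of $v$. We denote by $V(F)$ the set of valuations $v$ of $F$ such that
\[
\trdeg_k\kappa(v)+\dim_\Q\bigl(|F^\times|_v/|K^\times|\bigr)\otimes\Q=\trdeg_KF .
\]
For $E\subset F$, restriction maps $V(F)$ to $V(E)$ by Abhyankar's inequality. The fibre over $v$ is written $V(F)_v$.

Call two extensions $L_1,L_2$ of $k$ of finite transcendence degree \emph{equivalent} if, for suitable variables, $L_1(a_1,\dots,a_r)$ and $L_2(b_1,\dots,b_s)$ have $k$-isomorphic perfect closures. The class of $L$ is written $[L]$, and $\mathcal A$ is the free abelian group on these classes.

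%----------------------------------------------------------------
\section{Structure theorems of curves over valued fields}

We begin with the standard description of a Berkovich curve.

\begin{theorem}[{\cite[Chapter 4]{Be}, \cite{BPR}, \cite[Section 4]{ABBR}}]\label{t:skel}
Let $C$ be a complete algebraically closed non-trivially valued field with residue field $\ell$. Let $Y$ be a smooth connected projective curve over $C$, with a semistable model.

{\rm (1)} The space $Y^{\rm an}$ contains a connected finite metric graph $\Sigma$, the skeleton. Its vertices correspond to the components of the special fibre, and their residue fields are the function fields of these components. Its open edges correspond to the nodes. The complement of $\Sigma$ is a disjoint union of open discs, each with one boundary point. All points of an open edge, or of one of these discs, reduce to the same closed point.

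{\rm (2)} A point of type $3$ has residue field $\ell$. A point of type $2$ which is not a vertex has residue field $\ell(u)$, and the directions at it correspond to the places of $\ell(u)/\ell$.

{\rm (3)} Passing to a dominating semistable model enlarges the skeleton and its set of vertices.

{\rm (4)} For a non-zero rational function $f$, the function $\log|f|$ is piecewise linear on $\Sigma$. A non-constant $f$ maps $\Sigma$ piecewise linearly onto a finite subtree of $(\PP^1)^{\rm an}$.
\end{theorem}

Let $E\subset F$ be function fields such that $\trdeg_EF=1$ and $E$ is algebraically closed in $F$. Let $F'/F$ be a finite Galois extension, let $E'$ be the algebraic closure of $E$ in $F'$, and let $Y$ be the smooth projective curve over $E'$ with function field $F'$. Given $v\in V(E)$, choose an extension $\bar v$ to $\bar E$, with decomposition group $D$, completion $C$ and residue field $\ell$. The group
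\[
D^+=D\times_{\Gal(E'/E)}\Gal(F'/F)\ \subset\ \Gal(\bar EF'/F)
\]
acts on the points of type $2$ and $3$ of $Y_C^{\rm an}$, by isometries and with finite orbits. The quotient is $V(F)_v$.

\begin{theorem}[{de Jong \cite{dJ}, Temkin \cite{Te}}]\label{t:ss}
In this situation, let $\cX$ be a model of $F'$ and let $N\ge1$. After replacing $F'$ by its composite with a finite Galois extension of $E$, there are $\Gal(F'/F)$-equivariant models $\cY$ of $F'$ and $\cB$ of $E'$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] $\cY$ dominates $\cX$, and $\cY\to\cB$ is a semistable curve with generic fibre $Y$.
\item[{\rm (ii)}] For every $\bar v$, no element of $D^+$ reverses an edge of the resulting skeleton of $Y_C^{\rm an}$.
\item[{\rm (iii)}] There is a finite set of sections of $\cY\to\cB$ which, for every $\bar v$, meets each component of the reduction of $Y_C$ in at least $N$ distinct smooth points.
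\end{enumerate}
\end{theorem}

\begin{proof}
(i) Take a normal equivariant model which dominates $\cX$ and maps to an equivariant model of $E'$. Make the map flat by modifying the base \cite{RG}. After an alteration of the base it has a projective stable modification \cite[Theorems 1.1 and 1.5]{Te}. We may enlarge the altered base to a normal equivariant model of a Galois extension of $E$. The group action then lifts, by the uniqueness of the stable modification \cite[Corollary 1.3]{Te}.

(ii) Blow up the first Fitting ideal of $\Omega_{\cY/\cB}$ and apply (i) again to the result. At a node with equation $u_1u_2=c$ this ideal is $(u_1,u_2)$. Hence the midpoint $|u_1|=|u_2|$ of every old edge becomes a vertex. The distance to the set of old vertices is $D^+$-invariant and is strictly monotone on each new edge. So no new edge is reversed.

(iii) Near any point of $\cB$, in the \'etale topology, there are $N$ pairwise disjoint sums of sections in the smooth locus, each meeting every component of the fibre at that point. Each sum is ample on this fibre, hence on the nearby fibres, so it meets all their components. Finitely many such neighbourhoods cover $\cB$. Enlarge $E'$ so that all these sections and their conjugates are defined over it, and replace $\cB$ by an equivariant model on which they are morphisms. Any valuation ring of $\bar E$ containing $R$ lifts to one of the neighbourhoods, so (iii) holds. The base change preserves (i) and (ii).
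\end{proof}

%----------------------------------------------------------------
\section{Preliminaries}

We use the following known results.

\begin{theorem}[{Ahmad, Hajja and Kang \cite[Theorem 3.1]{AHK}}]\label{t:ahk}
Let a finite group $H$ act on a rational function field $\lambda(u)$ so that $h\lambda=\lambda$ and $hu\in\lambda^\times u+\lambda$ for all $h\in H$. Then $\lambda(u)^H=\lambda^H(f)$ for some $f\in\lambda[u]$.
\end{theorem}

The same holds for a profinite group acting with open stabilizers: first take invariants under an open normal subgroup which fixes $u$.

\begin{theorem}[{Saltman; see \cite[Theorems 3.1 and 3.2]{Ka1}}]\label{t:salt}
Let $k'$ be an infinite field and let $G=A\rtimes G_0$, where $A$ is abelian of odd order prime to $|G_0|$. If $k'(G_0)$ is retract $k'$-rational, then so is $k'(G)$.
\end{theorem}

A \emph{semilinear} set is a finite Boolean combination of real half-spaces. Finite metric graphs, their products, and the quotients of these by finite groups of isometries may be regarded as semilinear sets. The Euler characteristic $\chi$ is additive and gives an open $d$-cell the value $(-1)^d$. Thus a half-open interval has Euler characteristic $0$. A function with values in $\mathcal A$ is \emph{constructible} if it has finitely many level sets and these are semilinear. Such a function has an integral $\int\psi\,d\chi\in\mathcal A$.

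\begin{theorem}[{\cite[Chapter 4]{vdD}}]\label{t:euler}
Let $f\colon S\to S'$ be a semilinear map and let $\psi$ be constructible on $S$. The integrals of $\psi$ over the fibres of $f$ form a constructible function on $S'$, whose integral is $\int_S\psi\,d\chi$.
\end{theorem}

We now describe the functions on $V(F)$ that will be integrated.

\begin{defn}\label{d:stable}
Let a finite group $\Gamma$ act on an $R$-scheme $\cX$ of finite type. A \emph{triple} $(\lambda,H,b)$ on $\cX$ consists of
\begin{itemize}
\item an extension $\lambda$ of $k$ of finite transcendence degree;
\item a profinite group $H$ with a continuous homomorphism $H\to\Gamma$, acting on $\lambda$ over $k$ with open stabilizers, not necessarily faithfully;
\item an $H$-equivariant $R$-morphism $b\colon\Spec\lambda\to\cX$.
\end{itemize}
A function $\Phi$ from triples to $\mathcal A$ is \emph{stable} if the following operations do not change its value.
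\begin{enumerate}
\item[(S1)] Passing to an isomorphic triple; or translating $b$ by $g\in\Gamma$ while conjugating $H\to\Gamma$ by $g$.
\item[(S2)] Passing to $(\lambda^{H_0},H/H_0,b)$, where $H_0$ is a closed normal subgroup with trivial image in $\Gamma$.
\item[(S3)] Enlarging $\lambda$, together with the action of $H$, either to a purely inseparable extension, or to a rational function field $\lambda(u)$ with $hu\in\lambda^\times u+\lambda$ for all $h$.
\end{enumerate}

Now let $F'/F$ be a finite Galois extension with group $\Gamma$, and let $\cX$ be an equivariant model of $F'$. An extension of $v\in V(F)$ to a Galois extension $\Omega\supset F'$ of $F$ gives a triple: its residue field, its decomposition group, and its reduction on $\cX$. Let $\psi(v)$ be the value of a stable function $\Phi$ on this triple. It is independent of the extension of $v$ by (S1). It is independent of $\Omega$ by (S2) and (S3), because the invariants of a decomposition group in the residue field are purely inseparable over the residue field below. A function $\psi\colon V(F)\to\mathcal A$ of this form is called \emph{admissible}, and we say that it is \emph{presented} on $\cX$.
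\end{defn}

By Theorem \ref{t:ahk}, the function $(\lambda,H,b)\mapsto[\lambda^H]$ is stable. Hence
\[
\varphi(v)=[\kappa(v)]
\]
is admissible, and it is presented on every equivariant model.

A function presented on $\cX$ is also presented on any equivariant model, of any larger finite Galois extension, which dominates $\cX$. Therefore sums of admissible functions are admissible. For $f\in F$, the product of an admissible function with the indicator function of $\{|f|\le1\}$ is admissible too. Indeed, on a model where $f$ is a morphism to $\PP^1_R$, the condition reads $f(b)\ne\infty$.

\begin{lemma}\label{l:fibre}
Let $\Gamma\to\Gamma_0$ be a surjection of finite groups, and let $\mathcal Z\to\cB$ be an equivariant morphism from a $\Gamma$-scheme to a $\Gamma_0$-scheme, both of finite type over $R$. Let $\Phi$ be a stable function on $\mathcal Z$. For a triple $(\lambda,H,b)$ on $\cB$, put $H^+=H\times_{\Gamma_0}\Gamma$ and
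\[
\Phi_{\mathcal Z}(\lambda,H,b)=\sum_\xi\Phi\bigl(\kappa(\xi),H^+_\xi,\xi\bigr),
\]
where $\xi$ runs over representatives of the $H^+$-orbits of generic points of $\mathcal Z\times_\cB\Spec\lambda$, and $H_\xi^+$ is the stabilizer. Then $\Phi_{\mathcal Z}$ is stable. More precisely, each of {\rm (S1)--(S3)} induces a bijection of the sets of orbits which preserves the individual terms.
\end{lemma}

\begin{proof}
This is clear for (S1). In (S2), the extension $\lambda/\lambda^{H_0}$ is Galois. So $H_0\times1\subset H^+$ permutes transitively the generic points $\xi$ above a generic point $\xi_0$ of the fibre over $\lambda^{H_0}$, and the stabilizer of $\xi$ in $H_0$ has fixed field $\kappa(\xi_0)$. The two terms thus differ by (S2). In (S3), the generic points correspond bijectively, and $\kappa(\xi)$ is replaced by a purely inseparable extension or by $\kappa(\xi)(u)$. The two terms then differ by (S3).
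\end{proof}

%----------------------------------------------------------------
\section{Main results}

\begin{defn}\label{d:core}
Let $E\subset F$ be function fields, let $\psi$ be a function on $V(F)$, and let $v\in V(E)$. If $F/E$ is finite, $(\int_{F/E}\psi)(v)$ is the sum of $\psi$ over the finite set $V(F)_v$.

Suppose that $\trdeg_EF=1$. A \emph{core} for $\psi$ is a finite graph $\cT\subset V(F)_v$ such that
\begin{itemize}
\item $\psi$ is constant on each open edge of $\cT$;
\item each point outside $\cT$ is joined to $\cT$ by a unique arc which meets $\cT$ only at its end;
\item on each such arc, oriented towards $\cT$, the function $\psi$ is a right-continuous step function.
\end{itemize}
If a core exists, we put $(\int_{F/E}\psi)(v)=\int_\cT\psi\,d\chi$.

Attaching one of these arcs to $\cT$ gives, after subdivision, another core. It has the same integral, since we have added half-open intervals on which $\psi$ is constant. Two cores can be enlarged in this way until they meet in every connected component. Their union is then obtained from either one by attaching finitely many arcs. So the integral does not depend on the core.
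\end{defn}

\begin{lemma}\label{l:curve}
Let $\trdeg_EF\le1$ and let $\psi$ be admissible on $V(F)$.

{\rm (1)} The function $\int_{F/E}\psi$ is defined on $V(E)$ and is admissible.

{\rm (2)} If $E\subset F_1\subset F$, then $\int_{F/E}\psi=\int_{F_1/E}\int_{F/F_1}\psi$.
\end{lemma}

\begin{proof}
Step 1. Suppose that $F/E$ is finite. Present $\psi$ by $\Phi$ on a $\Gamma$-equivariant model of $F'$, where $F'/E$ is Galois with group $\Gamma$. Put $\Gamma_1=\Gal(F'/F)$. Then $\int_{F/E}\psi$ is presented by
\[
(\lambda,H,b)\longmapsto\sum_{g\in\Gamma_1\backslash\Gamma/H}\Phi(\lambda,H_g,gb),
\]
where $H_g$ is the inverse image of $g^{-1}\Gamma_1g$ in $H$, mapped to $\Gamma_1$ by conjugation. The operations (S1)--(S3) preserve this sum term by term.

\medskip
Step 2. Suppose that $\trdeg_EF=1$ and that $E$ is algebraically closed in $F$. Choose $\cY\to\cB$ satisfying (i) and (ii) of Theorem \ref{t:ss}, with $\psi$ presented on $\cY$ by $\Phi$. Fix $\bar v$ and let $\Sigma\subset Y_C^{\rm an}$ be the skeleton. We claim that $\Sigma/D^+$ is a core.

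Let $w$ be a point of type $2$ or $3$ which is not a vertex, with stabilizer $H_w\subset D^+$ and reduction $b\in\cY(\ell)$. The group $H_w$ fixes a direction at $w$. If $w\notin\Sigma$, it fixes the direction towards $\Sigma$. If $w$ lies on an edge, it fixes both directions along the edge, by (ii). So either $\kappa(w)=\ell$, or $\kappa(w)=\ell(u)$ and $H_w$ fixes the place $u=\infty$, which means that it acts affinely on $u$. By (S3),
\begin{equation}\label{e:stab}
\psi(w)=\Phi(\ell,H_w,b).
\end{equation}

On an open edge, both $H_w$ and $b$ are constant. On an arc running towards $\Sigma$ inside a disc, $b$ is constant and $H_w$ increases. The group $H_w$ is open, so it changes only finitely many times. The arcs from the finitely many conjugates of $w$ are disjoint near their starting points, so $H_w$ is right-continuous. This proves the claim.

By (ii), the vertices and open edges of $\Sigma/D^+$ are the orbits of components and of nodes. Let $\mathcal N$ be the non-smooth locus of $\cY\to\cB$. Then $\int_{F/E}\psi$ is presented on $\cB$ by $\Phi_\cY-\Phi_{\mathcal N}$, which is stable by Lemma \ref{l:fibre}.

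\medskip
Step 3. If $F_1/E$ is finite, then $V(F)_v$ is the disjoint union of the fibres over the extensions of $v$ to $F_1$. This gives (2) in that case. Taking for $F_1$ the algebraic closure of $E$ in $F$, we obtain (1) in general.

It remains to prove (2) when $F/F_1$ is finite and $\trdeg_EF_1=1$. We may assume that $E$ is algebraically closed in $F_1$. Apply Step 2 to $F_1/E$, with $F'\supset F$ and with a model presenting both $\psi$ and $\int_{F/F_1}\psi$. The same family $\cY\to\cB$ serves for $F$ over the algebraic closure of $E$ in $F$. The resulting core in $V(F)_v$ is the inverse image of the core in $V(F_1)_v$, and each of its cells maps bijectively onto a cell. So the two integrals agree.
\end{proof}

\begin{theorem}\label{t:fubini}
Let $E$ be a function field, let $F=E(s,t)$ be the rational function field in two variables, and let $\psi$ be admissible on $V(F)$. Then
\[
\int_{E(s)/E}\ \int_{F/E(s)}\psi=\int_{E(t)/E}\ \int_{F/E(t)}\psi .
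\]
\end{theorem}

\begin{proof}
Split $\psi$ into four admissible parts, according to whether $|s|\le1$ and whether $|t|\le1$. Inverting $s$ or $t$ does not change the statement, so we may assume that $\psi$ vanishes unless $|s|,|t|\le1$. Fix $v\in V(E)$ and let $\bar v,D,C,\ell$ be as in Section 2. We will express the left side at $v$ in a form which is symmetric in $s$ and $t$.

\medskip
Step 1. Let $\TT$ be the tree of closed discs of positive radius inside the closed unit disc of $C$. It is ordered by inclusion, and its top is the Gauss point. A \emph{finite subtree} will mean a $D$-stable union of finitely many arcs ending at the Gauss point.

Let $P=\{w\in V(F)_v:|s|_w\le1,\ |t|_w\le1\}$. Extend $w\in P$ to $\bar E(s,t)$ compatibly with $\bar v$, and restrict the extension to $\bar E(s)$ and to $\bar E(t)$. This defines a map
\[
m\colon P\longrightarrow(\TT\times\TT)/D .
\]
Write $w\le w'$ if $|f|_w\le|f|_{w'}$ for all $f\in E[s,t]$. Each fibre of $P\to V(E(s))$ consists of the points of type $2$ and $3$ of a unit disc with coordinate $t$. On it, $\le$ is the usual order: the points above $w$ form the arc from $w$ to the Gauss point.

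If $w$ is the Gauss point of its fibre, put $j(w)=\psi(w)$. Otherwise let $j(w)$ be $\psi(w)$ minus the value of $\psi$ just above $w$ in that fibre. Then $j$ has finite support in each fibre, and its sum over the fibre is the value of $g=\int_{F/E(s)}\psi$. For a finite subtree $T$, let $g_T$ be the partial sum over those $w$ for which the second coordinate of $m(w)$ lies in $T$.

Let $M$ be the fibre of $m$ over the class of $(\sigma,\tau)$, where $\tau$ has centre $a\in\bar E$ and radius $r$. Let $w\in M$, lifted so that its restrictions are $\sigma$ and $\tau$. As we ascend from $w$ in its fibre over $E(s)$, the value of $m$ stays fixed until we reach the disc $|t-a|\le r$, and after that it differs. Thus $M$ has a greatest element $\mu$, and the elements of $M$ above $w$ form the arc from $w$ to $\mu$. Put
\[
\bar\psi(\sigma,\tau)=\psi(\mu)+\sum_{w\in M\setminus\{\mu\}}j(w).
\]
The right side depends only on the ordered set $(M,\le)$ and on the restriction of $\psi$ to it. \emph{Hence we get the same function $\bar\psi$ when the roles of $s$ and $t$ are exchanged.}

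\medskip
Step 2. We describe how the cores vary with $s$. Apply Theorem \ref{t:ss} to $F/E(s)$. We obtain $\cY\to\cB$, with function fields $F'\supset L$, such that $\psi$ is presented on $\cY$ and $t$ is a morphism $\cY\to\PP^1_R$. In (iii) we take $N=2d+1$, where $d=[F':L(t)]$; extending the constants does not change $d$. Now apply Theorem \ref{t:ss} to $E(s)/E$, the Galois extension $L/E(s)$, and a model of $L$ which dominates $\cB$ and on which $s$ is a morphism. This gives a curve $Z$ over $C$ with skeleton $\Sigma$.

Let $z\in Z^{\rm an}$ have type $2$ or $3$, with $|s|_z\le1$. Let $\cT_z$ be the part $|t|\le1$ of the core, constructed in Lemma \ref{l:curve}, over the restriction of $z$ to $E(s)$. It is a finite tree having the Gauss point as a vertex. So it is upward closed, and each of its edges ascends from one vertex to another. It has the following three properties.

\smallskip
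(a) \emph{If $z$ is not a vertex of $\Sigma$, then the graph $\cT_z$, labelled by the values of $\psi$, depends only on the reduction $b\in\cB(\ell)$ of $z$ and on the stabilizer $H_z$.}

Indeed, as in \eqref{e:stab}, the triple of $z$ is obtained from $(\ell,H_z,b)$ by (S3). Now use the last assertion of Lemma \ref{l:fibre}.

\smallskip
(b) \emph{Let a vertex $\alpha$ of $\cT_z$ be represented by a component $\xi$ of the reduction. Let $c_1,\dots,c_q\in L$ be the values of $t$ on those sections in {\rm (iii)} which pass through smooth points of $\xi$ where $t\neq\infty$. Then $\alpha$ is the smallest disc containing $c_1,\dots,c_q$.}

At most $d$ points of $\xi$ have $t=\infty$, so these sections lie in at least $d+1$ distinct residue discs on which $t$ is bounded. For any constant $a$, the function $t-a$ has only $d$ zeros, so it has none in one of these discs. By the maximum principle $|t-a|_\alpha=\max_i|c_i-a|$, which proves (b). Note that the $c_i$ are regular at the reduction of $z$ on $\cB$.

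\smallskip
(c) \emph{Let $S_0\subset P$ be the union of the trees $\cT_z$ for $z\in\Sigma$ with $|s|_z\le1$. Then $S_0$ is a semilinear set on which $\psi$ is constructible, and $m$ maps it semilinearly into $(T\times T')/D$ for some finite subtrees $T,T'$.}

Let $z$ run over one vertex or open edge of $\Sigma$. By (ii), this cell injects into $V(E(s))$. By (a), the labelled graph and the lists $c_1,\dots,c_q$ are constant on it. The vertex $\alpha$ has centre $c_1$ and radius $r_\alpha(z)=\max_i|c_i-c_1|_z>0$. The edge from $\alpha$ up to $\alpha'$ consists of the discs with centre $c_1$ and radius $\rho$, where $r_\alpha(z)<\rho<r_{\alpha'}(z)$. These sets are semilinear in $(z,\log\rho)$. On them $m$ is the class of $(s(z),\tau)$, where
\[
|t-a|_\tau=\max\{|c_1-a|_z,\ \rho\}\qquad(a\in C).
\]
The radii are bounded away from $0$, since each non-zero $c_i-c_1$ is bounded away from $0$ on $\Sigma$. So (c) follows from Theorem \ref{t:skel}(4).

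\medskip
Step 3. We claim that, for any finite subtrees $T_1$ and $T_2$, both integrands below are constructible and
\begin{equation}\label{e:box}
\int_{T_1/D}g_{T_2}\,d\chi=\int_{(T_1\times T_2)/D}\bar\psi\,d\chi .
\end{equation}
Neither side depends on the models. So we may choose them in such a way that $s(\Sigma)\supset T_1$ and that each $\cT_z$ contains the discs belonging to $T_2$, viewed as discs over $E(s)$. For this it suffices that finitely many functions $(s-a)/c$ and $(t-a)/c$, with $a,c\in\bar E$, be morphisms on the models.

Let $S$ be the part of $S_0$ which $m$ sends into $(T_1\times T_2)/D$. The fibre of $S$ over a point of $T_1/D$ is an upward closed finite subtree of some $\cT_z$. Since $j$ vanishes outside $\cT_z$, the integral of $\psi$ over this fibre is the value of $g_{T_2}$. The fibre of $S$ over a point of $(T_1\times T_2)/D$ is $M\cap\cT_z$, a finite tree with top $\mu$. For the same reason, the integral over it is the value of $\bar\psi$. By Theorem \ref{t:euler}, both sides of \eqref{e:box} equal $\int_S\psi\,d\chi$.

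\medskip
Step 4. Now fix one choice of models in Step 2. Put $T_1^0=s(\Sigma)\cap\TT$, and use (c) to choose $T_2^0$ with $m(S_0)\subset(T_1^0\times T_2^0)/D$. Let $T_1\supset T_1^0$ and $T_2\supset T_2^0$ be arbitrary finite subtrees. Then $g_{T_2}=g$ on $T_1^0/D$. The function $g$ is presented on $\cB$, so the image of $\Sigma$ is a core for it. Hence
\begin{equation}\label{e:left}
\Bigl(\int_{E(s)/E}g\Bigr)(v)=\int_{T_1^0/D}g_{T_2}\,d\chi .
\end{equation}

Let $z$ move towards $\Sigma$ inside a disc of $Z^{\rm an}\setminus\Sigma$ on which $|s|\le1$. The reduction $b$ is constant and $H_z$ is right-continuous. So, by (a), the labelled graph $\cT_z$ is constant on a half-open interval beginning at any given $z$. The functions $c_i$ in (b) are analytic on the disc, so each $|c_i-a|_z$ is continuous and non-decreasing. Therefore the second coordinate of $m(\alpha)$ moves continuously upwards in $\TT$ or stays fixed, for every vertex $\alpha$. As $T_2$ is closed and upward closed, the condition that this coordinate lie in $T_2$ is right-continuous in $z$. It follows that $g_{T_2}$ is right-continuous along the arcs ascending to $T_1^0$.

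We may therefore replace $T_1^0$ by $T_1$ in \eqref{e:left}. By \eqref{e:box}, the left side of the theorem at $v$ equals $\int_{(T_1\times T_2)/D}\bar\psi\,d\chi$ whenever $T_1$ and $T_2$ both contain a certain finite subtree. By the symmetry in Step 1, the same is true of the right side.
\end{proof}

For any extension $F/E$ of function fields, choose a transcendence basis $t_1,\dots,t_n$. Define $\int_{F/E}$ on admissible functions by composing the integrals along the tower
\[
F\supset E(t_1,\dots,t_n)\supset E(t_1,\dots,t_{n-1})\supset\dots\supset E .
\]
The \emph{volume} of $F$ is $\Vol(F)=\int_{F/K}\varphi$. It is an element of $\mathcal A$, because $V(K)$ is a point.

\begin{lemma}\label{l:vol}
{\rm (1)} The operator $\int_{F/E}$ is independent of the transcendence basis, and it is transitive in towers.

{\rm (2)} Let $\cB$ be an equivariant model of a finite Galois extension of $E$. If $F=E(t_1,\dots,t_n)$ and $\psi$ is presented on $\cB\times(\PP^1)^n$, then $(\int_{F/E}\psi)(v)$ is the value of $\psi$ at the Gauss extension of $v$.

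{\rm (3)} $\Vol(E(t_1,\dots,t_n))=\Vol(E)$. In particular, a stably $K$-rational field has volume $[k]$.
\end{lemma}

\begin{proof}
(1) Theorem \ref{t:fubini} allows us to permute the basis, and Lemma \ref{l:curve}(2) allows us to change its last element. By the exchange lemma these moves connect any two bases. For $E\subset F_1\subset F$, take a basis of $F_1/E$ followed by a basis of $F/F_1$. Transitivity follows by moving the finite step of $F_1/E$ past the later variables, one at a time, with Lemma \ref{l:curve}(2).

(2) The smooth family $\cB\times(\PP^1)^n\to\cB\times(\PP^1)^{n-1}$ may be used in Step 2 of Lemma \ref{l:curve}. Its skeleton is the Gauss point, and the integral is presented on its base. Now use induction on $n$.

(3) Apply (2) to $\varphi$. The Gauss extension of $v$ has residue field $\kappa(v)(t_1,\dots,t_n)$, so $\int_{E(t_1,\dots,t_n)/E}\varphi=\varphi$. Now use (1).
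\end{proof}

\begin{theorem}\label{t:volG}
For every finite group $G$, we have $\Vol(K(G))=[k(G)]$.
\end{theorem}

\begin{proof}
Let $n=|G|$ and take two sets of variables $x=(x_g)$ and $y=(y_g)$, each permuted regularly by $G$. Put
\[
E=K(x)^G,\qquad E_1=K(y)^G,\qquad F=K(x,y)^G .
\]
Let $u=(u_1,\dots,u_n)$ be the elementary symmetric functions of the $y_g$, and let $\delta\in R[u]$ be their discriminant. The scheme $\cU=\Spec R[y][1/\delta]$ is finite and \'etale over the open subscheme $\Spec R[u][1/\delta]$ of $(\PP^1_R)^n$.

On any function field containing $K(u)$, let $\varepsilon$ be the indicator function of the conditions $|u_1|,\dots,|u_n|\le1$ and $|1/\delta|\le1$. Then $\varepsilon\varphi$ is admissible. We compute $\int_{F/K}\varepsilon\varphi$ through $E_1$ and through $E$. Write $\Phi(\lambda,H,b)=[\lambda^H]$.

\medskip
Step 1. The invariants $\sum_gy_g^{\,i}x_g$, for $0\le i<n$, generate $K(x,y)$ over $K(y)$ by the Vandermonde determinant. So they generate $F$ over $E_1$. Since $\varepsilon$ is defined on $E_1$, Lemma \ref{l:vol}(2) gives $\int_{F/E_1}\varepsilon\varphi=\varepsilon\varphi$.

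Let $w\in V(K(u))$ satisfy $\varepsilon(w)=1$. By \'etaleness, the extensions of $w$ to $K(y)$ correspond to the points of the fibre of $\cU$ over $\kappa(w)$. The correspondence preserves residue fields and stabilizers. Hence $\int_{E_1/K(u)}\varepsilon\varphi$ is presented on $(\PP^1_R)^n$ by the stable function $\Phi_\cU$ of Lemma \ref{l:fibre}, taken for the surjection $G\to1$. Over the Gauss valuation the fibre is a single point, with residue field $k(y)$. By Lemma \ref{l:vol},
\begin{equation}\label{e:one}
\int_{F/K}\varepsilon\varphi=[k(y)^G]=[k(G)].
\end{equation}

\medskip
Step 2. Let $\cB$ be a $G$-equivariant model of $K(x)$. The extension $K(x,u)/E(u)$ is Galois with group $G$. Let $w\in V(E(u))$ satisfy $\varepsilon(w)=1$, and choose an extension $w'$ to $K(x,u)$. The extensions of $w$ to $F$ correspond to the orbits of the decomposition group of $w'$ on the extensions of $w'$ to $K(x,y)$. As in Step 1, the latter are the points of the fibre of $\cU$ over $\kappa(w')$. Hence $\int_{F/E(u)}\varepsilon\varphi$ is presented on $\cB\times(\PP^1)^n$ by $\Phi_{\cB\times\cU}$, now taken for the identity $G\to G$.

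Let $v\in V(E)$ and choose an extension to $K(x)$, with valuation ring $\mathcal O$, residue field $\lambda$ and decomposition group $H\subset G$. Lemma \ref{l:vol}(2) gives
\begin{equation}\label{e:two}
\Bigl(\int_{F/E}\varepsilon\varphi\Bigr)(v)=[\lambda(y)^H].
\end{equation}

\medskip
Step 3. We show that $\lambda(y)^H$ is rational over $\lambda^H$, although $H$ need not act faithfully on $\lambda$. The invariant linear forms $\sum_gx_g^{\,i}y_g$, for $0\le i<n$, are a basis of $\bigoplus_gK(x)\,y_g$. Let $W_i$ be the span of the first $i$ of them, and let $\Lambda=\bigoplus_g\mathcal O\,y_g$. The $\mathcal O$-module $\Lambda/(\Lambda\cap W_i)$ is finitely generated and torsion free, hence free. So the images of the modules $\Lambda\cap W_i$ form a complete $H$-stable flag in $\bigoplus_g\lambda\,y_g$.

Choose a basis $f_1,\dots,f_n$ adapted to this flag. Then $\lambda(y)=\lambda(f_1,\dots,f_n)$ and
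\[
hf_i\in\lambda^\times f_i+\lambda f_1+\dots+\lambda f_{i-1}\qquad(h\in H).
\]
Applying Theorem \ref{t:ahk} $n$ times proves the assertion.

Therefore the right side of \eqref{e:two} is $[\lambda^H]=\varphi(v)$, and $\int_{F/K}\varepsilon\varphi=\int_{E/K}\varphi=\Vol(K(G))$. Compare this with \eqref{e:one}.
\end{proof}

It remains to deal with inseparability. The last paragraph of the next proof is the usual argument for obtaining a generic extension from a rational subfield; compare \cite{Sa1,KM}.

\begin{lemma}\label{l:generic}
Let $k$ be a field of characteristic $p>0$ such that $[k(G)]=[k]$. Then $k(G)(a_1,\dots,a_r)$ is a finite purely inseparable extension of a $k$-rational field for some variables $a_1,\dots,a_r$. Moreover $G$ has a generic Galois extension over every infinite field containing $k$.
\end{lemma}

\begin{proof}
For suitable variables $a=(a_1,\dots,a_r)$, the perfect closure of $M=k(G)(a)$ is that of a rational function field $k(b)=k(b_1,\dots,b_s)$. Replacing the $b_i$ by their images under a power of the Frobenius map, we may assume that they lie in $M$. Then $M/k(b)$ is purely inseparable and finitely generated, hence finite. Since $M/k$ is regular, this situation persists when $k$ is enlarged. So assume that $k$ is infinite.

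Let $L=k(x_g:g\in G)(a)$, so that $L^G=M$. Choose a power $q$ of $p$ with $M^q\subset k(b)$, and let $N$ be the composite of $k(b)$ and $L^q$. The group $G$ acts faithfully on $N$ and fixes $k(b)$. Also $[N:k(b)]\le[L^q:M^q]=|G|$. Hence $N/k(b)$ is Galois with group $G$. Choose $A=k[b][1/f]$ such that its integral closure $B$ in $N$ is a $G$-Galois algebra over $A$. Then $B\subset k[x,a][1/h]$ for some non-zero $G$-invariant polynomial $h$.

Let $S$ be a $G$-Galois algebra over a field $k_1\supset k$. Each $(\theta,c)\in S\times k_1^r$ defines a $G$-homomorphism $k[x,a]\to S$ by $x_g\mapsto g\theta$ and $a\mapsto c$. The image of $h$ lies in $k_1$ and is a polynomial function of $(\theta,c)$. This polynomial is non-zero, as one sees over a field which splits $S$. Since $k_1$ is infinite, some $(\theta,c)$ gives a $G$-homomorphism $B\to S$. The induced map $B\otimes_Ak_1\to S$ is a morphism of $G$-Galois algebras, hence an isomorphism. Thus $B/A$ is generic.
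\end{proof}

\bigskip
We can now prove the theorems stated in Section 1.

\begin{proof}[Proof of Theorem \ref{t:local}]
By Theorem \ref{t:volG} and Lemma \ref{l:vol}(3), we have $[k(G)]=\Vol(K(G))=[k]$ in $\mathcal A$. Since $\mathcal A$ is free on the classes of fields, $k(G)$ is equivalent to $k$. Apply Lemma \ref{l:generic} and the equivalence recalled in Definition \ref{d:rat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Consider (3), and let $\mathfrak p$ be the kernel of $\mathcal O_K\to k$. If $\mathfrak p=0$, then $k(G)$ is stably rational by extension of scalars. Otherwise apply Theorem \ref{t:local} to the localization of $\mathcal O_K$ at $\mathfrak p$. Statement (1) is the case $K=\Q$. For (2), a stable birational equivalence over $\C$ between varieties defined over $\Q$ specializes to one over a number field $K$, and $\mathcal O_K$ maps to every algebraically closed field.
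\end{proof}

\begin{proof}[Proof of Theorem \ref{t:igp}]
Hilbertian fields are infinite, so $G$ has a generic Galois extension over each of them by Theorem \ref{t:global}. Both assertions are then consequences of Hilbert's irreducibility theorem, combined in the second case with weak approximation in the parameters; see \cite[Section 5]{Sa1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:frob}]
The case of characteristic $2$ is \cite[Theorem 1.8]{Ka1}, so let $p=\operatorname{char}k$ be odd. We follow the reduction in that paper. By \cite[Theorems 2.1, 2.8, 2.9 and Lemma 4.9]{Ka1}, the group $G$ is obtained from a group $G_+$ by successive semidirect products of the kind in Theorem \ref{t:salt}. Here $G_+$ is either $SL_2(\mathbb F_5)$ or the double cover $\widehat S_5$ of $S_5$ which contains $SL_2(\mathbb F_5)$ and in which transpositions lift to elements of order $4$. It suffices to treat $G_+$.

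The field $\Q(SL_2(\mathbb F_5))$ is rational by Plans \cite[Theorem 14]{Pl}. By Kang and Zhou \cite[Theorem 1.4]{KZ}, $K(\widehat S_5)$ is rational for every field $K$ of characteristic $0$ such that $K(\zeta_8)/K$ is cyclic. This applies to $K=\Q_p$, because $\Q_p(\zeta_8)/\Q_p$ is unramified. So $\Q_p(G_+)$ is rational in both cases. Apply Theorem \ref{t:local} with $R=\mathbb Z_p$.
\end{proof}

%----------------------------------------------------------------
\section{Remarks about the hypotheses}

Theorem \ref{t:volG} also applies to groups for which Noether's problem fails. Together with Lemma \ref{l:vol}(3), it shows that if $K(G_1)$ and $K(G_2)$ are stably isomorphic over $K$, then $k(G_1)$ and $k(G_2)$ have isomorphic perfect closures after variables are adjoined.

The transfer goes in one direction only.

\begin{example}
The cyclic group of order $8$ has a generic Galois extension over every infinite field of positive characteristic, but not over $\Q$ \cite[Theorem 3.2]{Ka1}. Similarly, Saltman \cite{Sa3} constructed $p$-groups $G$ for which $\C(G)$ is not retract rational, whereas $k(G)$ is rational in characteristic $p$ by Kuniyoshi's theorem. For these groups $\Vol(K(G))=[k]$, so the volume at $p$ does not detect the failure of stable rationality.
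\end{example}

Two natural strengthenings are not proved here. We do not know whether the purely inseparable extension in Theorem \ref{t:local} can be removed. Nor do we know whether retract rationality of $K(G)$ is enough for the second conclusion of that theorem; the proof uses the invariance of the volume under stable isomorphism.

%----------------------------------------------------------------
\begin{thebibliography}{ABBR}

\bibitem[ABBR]{ABBR} O. Amini, M. Baker, E. Brugall\'e and J. Rabinoff, \textit{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. 2 (2015), Art. 7.

\bibitem[AHK]{AHK} H. Ahmad, M. Hajja and M. Kang, \textit{Rationality of some projective linear actions}, J. Algebra 228 (2000), 643--658.

\bibitem[AV]{AV} E. Ambrosi and D. Valloni, \textit{Reduction modulo $p$ of the Noether problem}, arXiv:2302.04153.

\bibitem[Be]{Be} V. G. Berkovich, \textit{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

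\bibitem[BPR]{BPR} M. Baker, S. Payne and J. Rabinoff, \textit{On the structure of nonarchimedean analytic curves}, Contemp. Math. 605 (2013), 93--121; arXiv:1404.0279.

\bibitem[dJ]{dJ} A. J. de Jong, \textit{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997), 599--621.

\bibitem[HK]{HK} E. Hrushovski and D. Kazhdan, \textit{Integration in valued fields}, in ``Algebraic geometry and number theory'', Progr. Math. 253, Birkh\"auser, 2006, 261--405.

\bibitem[HL]{HL} E. Hrushovski and F. Loeser, \textit{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.

\bibitem[Ka1]{Ka1} M. Kang, \textit{Frobenius groups and retract rationality}, arXiv:1204.1796.

\bibitem[Ka2]{Ka2} M. Kang, \textit{Retract rational fields}, J. Algebra 349 (2012), 22--37; arXiv:0911.2521.

\bibitem[KM]{KM} G. Kemper and E. Mattig, \textit{Generic polynomials with few parameters}, J. Symbolic Comput. 30 (2000), 843--857.

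\bibitem[KT]{KT} M. Kontsevich and Yu. Tschinkel, \textit{Specialization of birational types}, Invent. Math. 217 (2019), 415--432.

\bibitem[KZ]{KZ} M. Kang and J. Zhou, \textit{Noether's problem for $\widehat S_4$ and $\widehat S_5$}, Pacific J. Math. 258 (2012), 349--368.

\bibitem[NS]{NS} J. Nicaise and E. Shinder, \textit{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. 217 (2019), 377--413.

\bibitem[Pl]{Pl} B. Plans, \textit{On Noether's problem for central extensions of symmetric and alternating groups}, J. Algebra 321 (2009), 3704--3713.

\bibitem[RG]{RG} M. Raynaud and L. Gruson, \textit{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971), 1--89.

\bibitem[Sa1]{Sa1} D. J. Saltman, \textit{Generic Galois extensions and problems in field theory}, Adv. Math. 43 (1982), 250--283.

\bibitem[Sa2]{Sa2} D. J. Saltman, \textit{Retract rational fields and cyclic Galois extensions}, Israel J. Math. 47 (1984), 165--215.

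\bibitem[Sa3]{Sa3} D. J. Saltman, \textit{Noether's problem over an algebraically closed field}, Invent. Math. 77 (1984), 71--84.

\bibitem[STZ]{STZ} F. Scavia, Yu. Tschinkel and Z. Zhang, \textit{Noether's problem for alternating groups}, arXiv:2612.15264.

\bibitem[Te]{Te} M. Temkin, \textit{Stable modification of relative curves}, J. Algebraic Geom. 19 (2010), 603--677; arXiv:0707.3953.

\bibitem[vdD]{vdD} L. van den Dries, \textit{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge Univ. Press, 1998.

\end{thebibliography}

\end{document}
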